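# Rigorous derivation of a spatially inhomogeneous kinetic equation for a dense gas in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive a closed kinetic equation from Newton's laws for a gas so dense that each particle interacts at every instant with a diverging number of others. The limit is that of large dimension. The particles interact through a short-range pair potential and start from a chaotic state, with an arbitrary compactly supported distribution of position, velocity and temperature along finitely many directions. The limit equation contains a nonlocal force and memory kernels that account for collisions of every order. Convergence holds at every reduced density, uniformly in the volume, and on the whole lifespan of the solution.

**Contents.** 1. Introduction. 2. Well-posedness. 3. Convergence statement. 4. Good configurations and stability. 5. Adjunction of one interaction. 6. Convergence for the random shift system. 7. Geometric estimates. 8. Convergence proof.

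## 1. Introduction

The Boltzmann equation describes a gas whose particles are almost always isolated and meet two at a time. Lanford [13] derived it from hard sphere dynamics for short times (see also [12]), and Deng, Hani and Ma [9] extended the derivation to the lifespan of a regular solution. Short-range potentials are treated in [10]. Finding a comparable equation for a dense gas is an old problem [8]. Ampatzoglou and Pavlović [3] proposed to approach it through
$$\partial_tf+v\cdot\nabla_xf=Q_2(f,f)+Q_3(f,f,f)+\cdots, \tag{1.1}$$
and obtained the first two terms for hard spheres supplemented by a three-body collision rule. In that limit a particle is still isolated for almost all of the time, and the cubic term comes from the added rule.

Here we use pair forces only, in a regime where the interaction energy is comparable to the kinetic energy and no truncation of (1.1) is made. The small parameter is the inverse of the dimension.

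### 1.1. Challenges of the dense regime

In a dense gas, correlations travel around closed chains of collisions. In high dimension such chains are rare, because two neighbours of a particle are typically $\sqrt2$ interaction ranges apart.

Physicists have used this to obtain closed equations, known as dynamical mean-field theory. Maimbourg, Kurchan and Zamponi [16] treated equilibrium; see also Szamel [19] and Liu, Biroli, Reichman and Szamel [15]. Agoritsas, Maimbourg and Zamponi treated homogeneous states out of equilibrium [1] and uniform shear [2]. These derivations are formal. Rigorous theories of a similar kind exist for models with independent random couplings [4, 7]. In a gas the couplings are the relative positions, which are not independent, and the set of interacting pairs changes with time.

A kinetic equation must also describe transport in space. The scale on which this happens is $d^{-1/2}$ interaction ranges, the size of one coordinate of the vector joining two neighbours. We let the state vary on this scale in $m$ directions. We have not found the resulting equation in the literature. For $m=0$ and a single temperature it is, up to notation, the equation of [1] for Newtonian dynamics started from uniformly random positions.

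### 1.2. Dynamics of finitely many particles

Fix an integer $m\ge0$, a reduced density $\varphi>0$, and a smooth function $U$ that vanishes on $[0,\infty)$ and whose derivatives of every order $\ge1$ are bounded. Attractive parts are allowed.

The particles move in $\mathbb R^m\times\mathbb T_L^d$, where the torus has any side $L\ge d$. The two components of a vector are marked $\parallel$ and $\perp$. The pair potential is $U(h_{ij})$, where
$$h_{ij}=\tfrac d2\big(|x_i-x_j|^2-1\big)$$
is the *gap*. With time measured in units of $1/d$, Newton's equations are
$$\dot x_i=v_i/d,\qquad \dot v_i=-\sum_{j\ne i}U'(h_{ij})(x_i-x_j). \tag{1.2}$$
We observe
$$q_i(t)=\sqrt d\,x_i^\parallel(t),\qquad u_i(t)=v_i^\parallel(t)/\sqrt d,\qquad \theta_i(t)=|v_i^\perp(t)|^2/d .$$

Let $f_0$ be a probability measure with compact support $\mathcal A\subset\mathbb R^m\times\mathbb R^m\times[0,\infty)$. We call $a=(q,u,\theta)\in\mathcal A$ a *label*. Let $(y_i)$ be a Poisson process on $\mathbb T^d_L$ with intensity $\rho$, where
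$$\rho\,|B_1|=\varphi d$$
and $B_r$ is the ball of radius $r$ in $\mathbb R^d$. Give the points independent labels $a_i=(q_i,u_i,\theta_i)$ with law $f_0$, and independent standard Gaussian vectors $g_i\in\mathbb R^d$. The initial state is
$$x_i(0)=(q_i/\sqrt d,\ y_i),\qquad v_i(0)=(\sqrt d\,u_i,\ \sqrt{\theta_i}\,g_i).$$
Each particle then has of order $d$ simultaneous interactions.

### 1.3. The kinetic equation

We write the equation along characteristics. A *state* $\mathbf S$ assigns to each label:

- a path $Q_a(t)\in\mathbb R^m$;
- a response function $G_a(t,s)$, which vanishes for $t\le s$;
- a covariance kernel $\Gamma_a(t,s)$.

All three are continuous in all variables. Let $\xi_a$ be a centred Gaussian process with covariance $\Gamma_a$, let $\eta_a(t)=\int_0^t\xi_a$, and let $C_a(t)=\mathbb E\,\eta_a(t)^2$.

For two labels $a,b$ take independent processes $\xi_a,\xi_b$, also when $a=b$, and put $G_{ab}=G_a+G_b$. A collision with initial transverse gap $h_0\in\mathbb R$ is described by
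$$h(t)=h_0+\eta_a(t)+\eta_b(t)+\tfrac12\big(C_a(t)+C_b(t)+|Q_a(t)-Q_b(t)|^2\big)-\int_0^tG_{ab}(t,s)U'(h(s))\,ds, \tag{1.3}$$
$$Z(t,s)=G_{ab}(t,s)-\int_s^tG_{ab}(t,\alpha)U''(h(\alpha))Z(\alpha,s)\,d\alpha . \tag{1.4}$$
The average over collisions is
$$\langle X\rangle_a=\varphi\int f_0(db)\int_{\mathbb R}e^{h_0}\,\mathbb E[X]\,dh_0 .$$
Define the coefficients
$$\begin{aligned}
F_a(t)&=-\big\langle U'(h(t))\,(Q_a(t)-Q_b(t))\big\rangle_a, & \kappa_a(t)&=\big\langle U''(h(t))+U'(h(t))\big\rangle_a,\\
R_a(t,s)&=\big\langle U''(h(t))Z(t,s)U''(h(s))\big\rangle_a, & M_a(t,s)&=\big\langle U'(h(t))U'(h(s))\big\rangle_a,
\end{aligned} \tag{1.5}$$
and the operator $\mathcal L_a\psi=\ddot\psi+\kappa_a\psi-\int_0^tR_a(t,s)\psi(s)\,ds$. A dot on a kernel denotes the derivative in its first variable. The **kinetic equation** is
$$\begin{aligned}
&\ddot Q_a=F_a,\qquad Q_a(0)=q,\quad \dot Q_a(0)=u,\\
&\mathcal L_aG_a(\cdot,s)=0\ \text{ for }t>s,\qquad \dot G_a(s+,s)=1,\\
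&\Gamma_a(t,s)=\theta\,\dot G_a(t,0)\dot G_a(s,0)+\int_0^t\!\!\int_0^s\dot G_a(t,\alpha)M_a(\alpha,\beta)\dot G_a(s,\beta)\,d\beta\,d\alpha .
\end{aligned} \tag{1.6}$$
The one-particle distribution $f(t)$ is the image of $f_0$ under $a\mapsto(Q_a(t),\dot Q_a(t),\Gamma_a(t,t))$.

The last line of (1.6) says that a transverse coordinate solves a generalized Langevin equation, driven by Gaussian noise of covariance $M_a$. The first line exchanges momentum between different points of space, as the Enskog equation does. For instance,
$$F_a(0)=-\varphi\Big(\int e^hU(h)\,dh\Big)\nabla_q\int e^{-|q-q'|^2/2}f_0(da').$$

### 1.4. Strategy of the derivation and statement of the main result

The precise statements are in Section 3.

***Statement of the main result.*** *Equation (1.6) has a unique maximal solution. As $d\to\infty$, uniformly in $L\ge d$ and on the whole lifespan of that solution, it gives the one-particle distribution of the gas, the trajectory of a typical particle, and the pair correlation within the interaction range. The lifespan can end only if the kinetic energy of some labels becomes unbounded.*

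We first prove convergence for a system in which the initial relative positions of all pairs are independent. This is a version of the random shift model of Mari and Kurchan [17]. There we remove one interaction and compute the effect of restoring it, which is the cavity idea of [19, 1, 15]. We then show that the true gas follows the random shift system near almost every particle.

The theorem concerns bounded forces and large dimension. It does not cover hard cores or a fixed dimension. We prove that the lifespan is infinite when $U\ge0$ and $f_0$ has finite support, but we do not know this for general $f_0$.

### 1.5. Difficulties faced in the proof of the main result

There is no invariant measure to supply a priori bounds, and a particle can reach $e^{C\sqrt d}$ others. We show that it meets only $O(d)$ of them by revealing the interactions in chronological order, in the manner of Verlet's neighbour lists [21].

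The second difficulty is that a large box contains arbitrarily dense spots. We cannot assume that their influence stays local. Even the construction of infinite dynamics out of equilibrium is delicate, and is known mainly in low dimension [11, 6]. We therefore let exceptional particles move arbitrarily.

The key estimate, Proposition 7.3, says that no ball of interaction range contains more than $Cd^{1.1}$ well-behaved particles, wherever it is centred. Errors then grow at most by a factor $\exp(Cd^{0.55})$, whereas the initial fraction of exceptional particles is $O(\exp(-d^{0.8}))$.

### 1.6. Notation

Constants $C,c>0$ may depend on $U,f_0,\varphi,m$, on the time $T$, and on the speed bound $K$ of Section 4. They do not depend on $d$ or $L$, and $d$ is always large. We write $\|\cdot\|$ for the Euclidean norm of a many-particle vector and for the operator norm. We write $\operatorname{tr}_d$ for $1/d$ times the trace of the transverse block of a matrix.

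For $\sigma$ uniform on the unit sphere of $\mathbb R^d$ we use the standard facts
$$\mathbb Ee^{\sigma\cdot z}\le e^{|z|^2/2d},\qquad \mathbb E\,\sigma\cdot A\sigma=\operatorname{tr}_dA,\qquad \operatorname{Var}(\sigma\cdot A\sigma)\le C\|A\|^2/d. \tag{1.7}$$
By Jensen's inequality, a path with $|\dot z|\le C\sqrt d$ satisfies, for each fixed $\lambda$,
$$\mathbb E\exp\Big(\lambda\int_0^T|\sigma\cdot\dot z|\Big)\le C_\lambda . \tag{1.8}$$

## 2. Well-posedness

Let $\|\mathbf S\|_t$ be the supremum of $|Q_a|+|G_a|+|\Gamma_a|$ over all labels and all times up to $t$. Given $\mathbf S$, compute the coefficients (1.5), and let $\Phi\mathbf S$ be the state defined by (1.6) with these coefficients. Since $M_a$ is positive semidefinite, so is the new $\Gamma_a$.

**Lemma 2.1.** *Let $t\le T$ and $\|\mathbf S\|_t,\|\mathbf S'\|_t\le k$. Let $X$ be an integrand in (1.5) with times at most $t$, or let $X=\Psi(h(t))$ with $\Psi\in C_b^2(\mathbb R)$ vanishing on $[0,\infty)$. For each pair of labels, $\int e^{h_0}\mathbb E[X]\,dh_0$ is bounded by $C_k$, and it changes by at most $C_k\|\mathbf S-\mathbf S'\|_t$ when $\mathbf S$ is replaced by $\mathbf S'$. Consequently*
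$$\|\Phi\mathbf S-\Phi\mathbf S'\|_t\le C_k\int_0^t\|\mathbf S-\mathbf S'\|_s\,ds. \tag{2.1}$$
*The same holds for any probability space of labels with values in $\mathcal A$.*

*Proof.* Regard $X$ as a function of $\xi=\xi_a+\xi_b\in L^1(0,t)$ and of the deterministic data $Q,C,G$. Apply Gronwall's lemma to (1.3), (1.4) and their derivatives. It shows that $X$, its first derivatives in the deterministic data, and its first two derivatives in $\xi$ are bounded. In particular, the second derivative in $\xi$ has a bounded kernel.

If $h_0>\|\xi\|_{L^1}$, then $h$ stays positive and all these quantities vanish. Moreover, by Jensen's inequality,
$$\int e^{h_0}\,\mathbb P(h_0\le\|\xi\|_{L^1})\,dh_0=\mathbb Ee^{\|\xi\|_{L^1}}\le C_k .$$
This proves the first bound.

Now interpolate linearly between the two states. By the Gaussian interpolation formula, the change of covariance contributes to the derivative of $\mathbb EX$ one half of its integral against the expected kernel. The whole derivative is thus at most $C_k\|\mathbf S-\mathbf S'\|_t\,\mathbb P(h_0\le\|\xi\|_{L^1})$, which gives the second bound.

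Finally, (1.6) determines $Q,G,\dot G$ by linear Volterra equations, and $M$ enters $\Gamma$ only under a time integral. This gives (2.1). ∎

**Theorem 2.2.** *Equation (1.6) has a unique maximal solution, on an interval $[0,T_*)$ with $T_*>0$. If $T_*<\infty$, then $\|\mathbf S\|_t\to\infty$ as $t\to T_*$.*

*Proof.* Let $\chi$ be Lipschitz, equal to $1$ on $[0,k]$ and to $0$ on $[k+1,\infty)$. Multiply $F_a(t),\kappa_a(t),R_a(t,s)$ by $\chi(\|\mathbf S\|_t)$, and multiply $M_a(t,s)$ by $\chi(\|\mathbf S\|_t)\chi(\|\mathbf S\|_s)$. This preserves positivity and makes the coefficients bounded.

On $[0,T]$ the modified map has bounded range and satisfies (2.1) on that range, so its iterates converge. Lemma 2.1 shows that continuity in the label is preserved. The fixed point solves (1.6) until its norm reaches $k$. Uniqueness follows from (2.1). Now let $k,T\to\infty$. ∎

**Remark 2.3.** All coefficients carry a factor $\varphi$, so the constant in (2.1) is $O(\varphi)$ as $\varphi\to0$. On a fixed time interval, the $n$-th iterate of $\Phi$, started from free motion, therefore approximates the solution to order $\varphi^{n+1}$. The first iterate involves isolated binary collisions. The second lets further particles disturb such a collision, and so on. This is the counterpart of the series (1.1).

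## 3. Convergence statement

Add to the system a particle numbered $0$, with $y_0=0$, an independent label $a\sim f_0$, and an independent Gaussian $g_0$. Call the resulting law $\mathbb P^0$. By the Mecke formula [14], the expected sum of a translation-covariant quantity over all particles equals $\rho L^d$ times its $\mathbb P^0$-expectation at particle $0$.

**Theorem 3.1 (Convergence).** *Let $T<T_*$. The following hold under $\mathbb P^0$ as $d\to\infty$, uniformly in $L\ge d$.*

*(i) In probability,*
$$\sup_{t,s\le T}\Big(|q_0(t)-Q_a(t)|+|u_0(t)-\dot Q_a(t)|+\big|d^{-1}v_0^\perp(t)\cdot v_0^\perp(s)-\Gamma_a(t,s)\big|\Big)\to0 .$$

*(ii) The label and any fixed number of coordinates of $v_0^\perp(\cdot)$ converge jointly in law, in the uniform topology. Given $a$, the limiting coordinates are independent copies of $\xi_a$.*

*(iii) Let $t\le T$, $\chi\in C(\mathcal A)$, and let $\Psi\in C^2_b(\mathbb R)$ vanish on $[0,\infty)$. Then, in probability,*
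$$\frac1d\sum_{j\neq0}\chi(a_j)\Psi(h_{0j}(t))-\big\langle\chi(b)\Psi(h(t))\big\rangle_a\to0 .$$

Part (i), the Mecke formula, and the law of large numbers for the initial labels give the following.

**Corollary 3.2.** *For $t<T_*$ and bounded continuous $\psi$,*
$$\frac1{\rho L^d}\sum_i\psi\big(q_i(t),u_i(t),\theta_i(t)\big)\to\int\psi\,df(t)\quad\text{in }L^1(\mathbb P).$$

**Theorem 3.3 (Lifespan).** *If $T_*<\infty$, then $|\dot Q_a(t)|^2+\Gamma_a(t,t)$ is unbounded on $\mathcal A\times[0,T_*)$. If $U\ge0$ and $f_0$ has finite support, then $T_*=\infty$.*

## 4. Good configurations and stability

### 4.1. The random shift system

Put $w_i=d\,(x_i-(0,y_i))$, $z_{ij}=w_i-w_j$, and $r_{ij}=y_i-y_j\in\mathbb R^d\subset\mathbb R^{m+d}$. Let $\bar h(r)=\frac d2(|r|^2-1)$. Then $\dot w_i=v_i$, $w_i(0)=(\sqrt d\,q_i,0)$, and (1.2) becomes
$$\ddot w_i=-\sum_jU'(h_{ij})\,n_{ij},\qquad n_{ij}=r_{ij}+\frac{z_{ij}}d,\qquad h_{ij}=\bar h(r_{ij})+r_{ij}\cdot z_{ij}+\frac{|z_{ij}|^2}{2d}. \tag{4.1}$$

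The *random shift system* is (4.1) for $N=\lceil\exp(d^{0.9})\rceil$ particles, where the vectors $r_{ij}=-r_{ji}$, $i<j$, are independent and uniform in $B_{\ell_*}$. The radius is fixed by $(N-1)/|B_{\ell_*}|=\rho$, so that $\ell_*-1\sim d^{-0.1}$.

In Sections 4 to 6 the labels $a_1,\dots,a_N\in\mathcal A$ are deterministic. The random configuration is $\omega=((g_i),(r_{ij}))$.

### 4.2. Good configurations

Fix $T$ and $K$. Let $I_i(t)$ be the set of $j$ such that $h_{ij}(s)\le9$ for some $s\le t$. Consider the following conditions, required for all $i$ and all $s\le t$.

- **(G1)** $|v_i(s)|\le K\sqrt d$.
- **(G2)** $\sum_{j\in I_i(t)}\big(1+d(r_{ij}\cdot\vartheta)^2\big)\le\Lambda d$ for every unit vector $\vartheta\in\mathbb R^d$.
- **(G3)** For every $y\in\mathbb R^d$, at most $d^{1.1}$ indices $j$ satisfy $|w_j^\perp(s)/d-r_{ij}-y|\le1+3/d$.

The configuration is *good up to $t$* if (G1) and (G2) hold. Call this event $\mathcal G_t$.

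On $\mathcal G_t$ we have $|I_i(t)|\le\Lambda d$. Hence any vectors $n_j=r_{ij}+O(d^{-1/2})$, $j\in I_i(t)$, satisfy
$$\sum_j(n_j\cdot z)^2\le C|z|^2,\qquad\Big|\sum_jc_jn_j\Big|^2\le C\sum_jc_j^2 . \tag{4.2}$$
This applies to $n_{ij}$. So there is a constant $A$ such that $|\dot v_i|\le(A-1)\sqrt d$ on $\mathcal G_t$.

**Lemma 4.1.** *Let $\tau$ be the first time at which some $|v_i|\ge K\sqrt d$, or $T$ if that is earlier. There is $\Lambda=\Lambda(K,T)$ such that (G2) and (G3) hold for $t=\tau$ with probability at least $1-e^{-d}$.*

*Proof.* Use the time grid $t_k=k/(4K\sqrt d)$. Before $\tau$, no gap changes by more than $1$ in one step. Reveal all the $g_i$. At each $t_k\le\tau$, put on a list every pair with $h_{ij}(t_k)\le10$, and reveal its vector $r_{ij}$.

Unlisted pairs exert no force before $t_{k+1}\wedge\tau$, so the revealed data determine the motion up to that time. Given these data, the unlisted $r_{ij}$ are independent and uniform on $B_{\ell_*}\setminus\Sigma_{ij}^k$. Here $\Sigma_{ij}^k$ is the set of $r\in B_{\ell_*}$ that would have put the pair on the list by time $t_k$.

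If $r=|r|\sigma\in\Sigma^k_{ij}$, then (4.1) gives $\bar h(r)\le10+2\int_0^{t_k}|\sigma\cdot\dot z_{ij}|$. Also $\rho\,|\{\bar h\le x\}|\le\varphi de^x$. Put $\gamma(r)=(1+d(r\cdot\vartheta)^2)/100$. Polar coordinates, the Cauchy–Schwarz inequality, (1.7) and (1.8) give the deterministic bound
$$\rho\int_{\Sigma_{ij}^k}e^{\gamma(r)}\,dr\le Cd .$$
In particular $|\Sigma_{ij}^k|\le|B_{\ell_*}|/2$. Therefore, for fixed $i$,
$$\exp\Big(\sum_{j\text{ listed with }i}\gamma(r_{ij})-\frac2{|B_{\ell_*}|}\sum_j\int_{\Sigma^k_{ij}}e^{\gamma}\Big)$$
is a supermartingale in $k$ with mean at most $1$. The subtracted term is at most $Cd$. Hence, for the final list, $\mathbb E\exp\sum\gamma(r_{ij})\le e^{Cd}$.

Every $j\in I_i(\tau)$ is listed with $i$. Markov's inequality and a union bound over $i$ and over a $\frac14$-net of $9^d$ unit vectors give (G2) for large $\Lambda$. They also bound the number of pairs listed with $i$ by $\Lambda d$.

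For (G3) it is enough to consider grid times, a $\frac1d$-net of $(Cd)^d$ points $y$ in $B_3$, and the radius $1+5/d$. Given the final revealed data, the number of unlisted $j$ being counted is a sum of independent Bernoulli variables. Its mean is at most $2\rho|B_{1+5/d}|\le Cd$, so it exceeds $d^{1.1}/2$ with probability at most $\exp(-d^{1.1})$. A union bound concludes the proof. ∎

### 4.3. Stability

Let $\nu_{ij}$ be the many-particle vector with $n_{ij}$ in slot $i$ and $-n_{ij}$ in slot $j$. Let $\Delta_{ij}$ be the matrix of the quadratic form $w\mapsto|w_i-w_j|^2$. The Hessian of the potential energy is
$$\mathsf H=\sum_{i<j}\Big(U''(h_{ij})\,\nu_{ij}\otimes\nu_{ij}+d^{-1}U'(h_{ij})\,\Delta_{ij}\Big).$$
Let $J(t,s)$ solve $\ddot J=-\mathsf H(t)J$ for $t>s$, with $J(s,s)=0$ and $\dot J(s+,s)=\mathrm{Id}$. Set $J=0$ for $t<s$, and denote its blocks by $J_{ij}$. On good configurations (4.2) gives $\|\mathsf H\|\le C$. So $J$ and $\dot J$ are bounded and Lipschitz on $\{t>s\}$.

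For two configurations with the same labels, put
$$D_{ij}=|\bar h(r_{ij})-\bar h(r_{ij}')|+\sqrt d\,|r_{ij}-r_{ij}'|,\qquad \operatorname{dist}^2=\sum_i|g_i-g_i'|^2+\sum_{i<j}\min(1,D_{ij}^2).$$

**Lemma 4.2.** *If both configurations are good up to $t$, then at all times up to $t$,*
$$\|w-w'\|+\|v-v'\|+\Big(\sum_{(i,j)\in I}\min(1,|h_{ij}-h'_{ij}|^2)\Big)^{1/2}+\|J-J'\|_{HS}+\|\dot J-\dot J'\|_{HS}\le C\operatorname{dist},$$
*where $I$ is the set of pairs with $j\in I_i(t)\cup I_i'(t)$.*

*Proof.* Let $\mathcal D$ be the set of pairs with $D_{ij}\ge1$. By (4.2), the forces due to these pairs have squared norm at most $C|\mathcal D|\le C\operatorname{dist}^2$ in each configuration.

On $I\setminus\mathcal D$ the vectors $r,r',n,n'$ differ by $O(d^{-1/2})$, so (4.2) holds for each of them on this set. We have
$$h-h'=\bar h(r)-\bar h(r')+(r-r')\cdot z+\Big(r'+\frac{z+z'}{2d}\Big)\cdot(z-z'),\qquad n-n'=r-r'+\frac{z-z'}d .$$
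Hence
$$\sum_{I\setminus\mathcal D}\big(|h-h'|^2+d\,|n-n'|^2\big)\le C\big(\operatorname{dist}^2+\|w-w'\|^2\big). \tag{4.3}$$
Write the difference of pair forces as $(U'(h)-U'(h'))n+U'(h')(n-n')$. Use (4.2) on the first term and the Cauchy–Schwarz inequality on the second. This gives $\|\ddot w-\ddot w'\|\le C(\operatorname{dist}+\|w-w'\|)$. Gronwall's lemma and (4.3) prove the first three bounds.

The first part of $\mathsf H$ is $\mathsf B^*\operatorname{diag}(U'')\mathsf B$, where $\mathsf B$ has rows $\nu_{ij}$ and $\|\mathsf B\|\le C$. Over $I\setminus\mathcal D$, the square of its Hilbert–Schmidt variation is at most $C\sum(|h-h'|^2+|n-n'|^2)$. For the second part of $\mathsf H$ the corresponding bound is
$$Cd^{-1}\sum_i\Big(\sum_j|U'(h_{ij})-U'(h'_{ij})|\Big)^2\le C\sum|h-h'|^2 .$$
The same estimates show that the pairs in $\mathcal D$ contribute at most $C|\mathcal D|$ in each configuration. So $\|\mathsf H-\mathsf H'\|_{HS}\le C\operatorname{dist}$, and Duhamel's formula gives the remaining bounds. ∎

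### 4.4. Self-averaging

We use the following inequality of Talagrand and Maurey [20, 18]. Let $\mathbb P$ be a finite product of standard Gaussian and standard exponential laws. Let $\mathsf c(x,x')$ be the sum of $|x_k-x_k'|^2$ over the Gaussian coordinates and of $\min(1,|x_k-x_k'|^2)$ over the exponential ones. Then, with a universal $C$ and for every measurable set $B$,
$$\mathbb P\Big(\inf_{x'\in B}\mathsf c(x,x')\ge C\lambda^2\Big)\le e^{-\lambda^2}/\mathbb P(B). \tag{4.4}$$

**Lemma 4.3.** *Suppose $\mathbb P(\mathcal G_t)\ge\frac12$, and let $X$ be $1$-Lipschitz for $\operatorname{dist}$ on $\mathcal G_t$. Then*
$$\mathbb P\big(|X-\mathbb E[X\mid\mathcal G_t]|\ge\lambda\ \big|\ \mathcal G_t\big)\le Ce^{-c\lambda^2}.$$

*Proof.* Write $r_{ij}=\ell_*e^{-E_{ij}/d}g_{ij}/|g_{ij}|$, with $E_{ij}$ exponential and $g_{ij}$ Gaussian. If $|g'_{ij}|\ge\sqrt d/2$, then $D_{ij}\le C(|E_{ij}-E'_{ij}|+|g_{ij}-g'_{ij}|)$. This lower bound holds for all pairs except with probability $N^2e^{-cd}$.

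Let $B$ be the part of $\mathcal G_t$ on which the lower bound holds for all pairs and $X$ lies on one side of its conditional median. Then $\mathbb P(B)\ge\frac15$, and $\operatorname{dist}^2\le C\mathsf c$ whenever the second configuration is in $B$. So (4.4) gives Gaussian tails about the median, and hence about the mean. ∎

Fix $\bar t\le T$ and write $\mathcal G=\mathcal G_{\bar t}$. Assume for now that
$$\mathbb P(\mathcal G)\ge1-e^{-cd}. \tag{4.5}$$
Define a state $\mathbf S^d$ on the label set $\{1,\dots,N\}$ by
$$Q_i(t)=\mathbb E[q_i(t)\mid\mathcal G],\quad G_i(t,s)=\mathbb E[\operatorname{tr}_dJ_{ii}(t,s)\mid\mathcal G],\quad\Gamma_i(t,s)=\mathbb E[d^{-1}v_i^\perp(t)\cdot v_i^\perp(s)\mid\mathcal G].$$

By Lemma 4.2, the three random variables being averaged are $Cd^{-1/2}$-Lipschitz for $\operatorname{dist}$. So are $u_i$, $\operatorname{tr}_d\dot J_{ii}$, $d^{-1}v_i^\perp(t)\cdot v_j^\perp(s)$, and the sum in Theorem 3.1(iii). Except for that sum, they are also uniformly Lipschitz in the time variables. Thus, for each fixed $\delta>0$:

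**(SA)** With probability at least $1-e^{-c_\delta d}$, all these variables are within $\delta$ of their conditional means, for all $i,j$ and all times. For the sum, the time is fixed.

We also need different particles to decorrelate. For signs $\epsilon_j$, each coordinate of $V=N^{-1/2}\sum_j\epsilon_jv_j^\perp(s)$ is $C$-Lipschitz. Its conditional mean is zero by reflection symmetry. Hence $\mathbb E[|V|^2\mid\mathcal G]\le Cd$. Choosing the signs suitably gives
$$\frac1N\sum_j\big|\mathbb E[d^{-1}v_i^\perp(t)\cdot v_j^\perp(s)\mid\mathcal G]\big|\le CN^{-1/2}.$$
Moreover $\sum_j(\|J_{ij}\|^2_{HS}+\|J_{ji}\|_{HS}^2)\le Cd$ on $\mathcal G$, and likewise for $\dot J$. By equicontinuity in time and (SA), we obtain:

**(D)** For each $i$, all but $o(N)$ indices $j$ are *decorrelated* from $i$. This means that $d^{-1}v_i^\perp(t)\cdot v_j^\perp(s)$, and $\operatorname{tr}_d$ of the $ij$ and $ji$ blocks of $J$ and $\dot J$, tend to zero in probability. All of this is uniform in time and in $i$.

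## 5. Adjunction of one interaction

Let $\Phi_d$ be the map of Section 2 for the label set $\{1,\dots,N\}$ with the uniform measure. Denote its collision averages by $\langle\cdot\rangle_i$.

**Proposition 5.1.** *Assume (4.5). Then $\|\mathbf S^d-\Phi_d\mathbf S^d\|_{\bar t}\to0$, and the corresponding convergence holds for $\dot Q_i$. Moreover, uniformly in $i$,*
$$\mathbb E\Big[\frac1d\sum_j\chi(a_j)\Psi(h_{ij}(t))\ \Big|\ \mathcal G\Big]-\big\langle\chi\,\Psi(h(t))\big\rangle_i\to0 .$$

The rest of this section is the proof. All the states involved are equicontinuous. Uniformity in the indices and in time therefore follows once each limit is checked along subsequences on which the states of the particles concerned converge.

### 5.1. Removing an interaction

Fix a pair $i,j$ and write $r=r_{ij}$. Let $\omega^0$ be the configuration with $r$ replaced by a fixed vector of length $\ell_*$. A superscript $0$ refers to $\omega^0$, which is independent of $r$.

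Suppose that $\omega$ is good and $|r|\ge(1+\ell_*)/2$. Then the pair does not interact, the two motions coincide, and $\omega^0$ is good. The condition on $|r|$ has probability $1-o(1)$. By independence, $\omega^0$ is good except with probability $2e^{-cd}$. The conclusions of (SA) and (D) hold for $\omega^0$ with probability tending to one.

Condition on $\bar h(r)=h_0$, with $h_0$ in a bounded interval. The direction $\sigma$ of $r$ is still uniform and independent of $\omega^0$. Let $\nu$ be the vector with $r$ in slot $i$ and $-r$ in slot $j$, and put $\zeta(t)=U'(h_{ij}(t))$.

**Lemma 5.2.** *Let $\Upsilon(t)=-\int_0^tJ^0(t,s)\,\nu\,\zeta(s)\,ds$. In probability, uniformly on $[0,\bar t]$,*
$$\|w-w^0-\Upsilon\|+\|v-v^0-\dot\Upsilon\|+\|\mathsf H-\mathsf H^0-U''(h_{ij})\,\nu\otimes\nu\|\to0 .$$

*Proof.* Condition on a good $\omega^0$. For any other pair $k,l$, the quantity $\nu^0_{kl}(t)\cdot J^0(t,s)\nu$ is a linear function of $\sigma$ with bounded norm, and it is Lipschitz in $t,s$. Apply (1.7) and a union bound over the $N^2$ pairs and a time grid. Since $d\cdot d^{-0.08}\gg\log N$, all these quantities are at most $d^{-0.04}$, with probability tending to one.

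On this event $|\nu_{kl}^0\cdot\Upsilon|\le Cd^{-0.04}$, whatever the bounded function $\zeta$ is.

Put $\delta w=w-w^0$ and $\varrho(t)=\sup_{s\le t}\|\delta w-\Upsilon\|$. As long as $\varrho\le d^{-0.02}$, we have $\|\delta w\|\le C$ and
$$|h_{kl}-h_{kl}^0|\le|\nu^0_{kl}\cdot\delta w|+C/d\le C(d^{-0.04}+\varrho).$$
The same bound holds along the segment from $w^0$ to $w$. So no pair with $l\notin I^0_k(\bar t)$ exerts a force, other than the pair $i,j$. By (4.2), the Hessian of the potential without the pair $i,j$ stays within $C(d^{-0.04}+\varrho)$ of $\mathsf H^0$ along the segment, in operator norm.

Since $\|\nu_{ij}-\nu\|\le Cd^{-1/2}$, it follows that
$$\big\|\delta\ddot w+\mathsf H^0\delta w+\zeta\nu\big\|\le C(d^{-0.04}+\varrho).$$
Duhamel's formula and Gronwall's lemma give $\varrho\le Cd^{-0.04}$. The restriction on $\varrho$ is therefore never reached, and all three limits follow. ∎

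### 5.2. The law of one collision

Suppose that $j$ is decorrelated from $i$. By (1.7), (SA) and (D), the form $r\cdot J^0_{kl}r$ with $k,l\in\{i,j\}$ equals $G_k+o(1)$ if $k=l$, and $o(1)$ otherwise. The same holds for $\dot J^0$.

Write $\sigma$ as a normalized Gaussian vector. Then $r\cdot v_i^0$ and $-r\cdot v_j^0$ are seen to be asymptotically independent centred Gaussian processes, with covariances $\Gamma_i$ and $\Gamma_j$. Their time integrals are tight in the uniform topology, because their second moments are bounded. Lemma 5.2 gives
$$r\cdot v_i(s)=r\cdot v_i^0(s)-\int_0^s\dot G_i(s,\alpha)\zeta(\alpha)\,d\alpha+o(1), \tag{5.1}$$
and the same formula for $-r\cdot v_j$ with $G_j$. Also
$$d^{-1}|z_{ij}|^2=C_i+C_j+|Q_i-Q_j|^2+o(1).$$
By (4.1), $h_{ij}$ solves (1.3) up to a uniform error $o(1)$. By Gronwall's lemma it is asymptotic in law to the solution $h$ of (1.3), jointly with $r\cdot v^0_i(s)$.

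For a function $\psi$, let $h'[\psi]$ be the derivative of $h$ when $\psi$ is added to the right side of (1.3). It solves $h'[\psi]=\psi-\int G_{ij}U''(h)h'[\psi]$. By (1.4),
$$h'[\psi](t)=\psi(t)-\int_0^tZ(t,s)U''(h(s))\psi(s)\,ds .$$
For deterministic $\psi$, therefore,
$$\big\langle U''(h(t))\,h'[\psi](t)+U'(h(t))\,\psi(t)\big\rangle_i=\kappa_i(t)\psi(t)-\int_0^tR_i(t,s)\psi(s)\,ds . \tag{5.2}$$

The last limit in Lemma 5.2 and Duhamel's formula give
$$J(t,s)=J^0(t,s)-\int_s^tJ^0(t,\alpha)\,U''(h_{ij}(\alpha))\,(\nu\otimes\nu)\,J(\alpha,s)\,d\alpha+o(1).$$
Apply this to the vector with $r$ in slot $i$, and take the scalar product with $\nu$. We obtain
$$r\cdot(J_{ii}-J_{ji})(t,s)\,r=h'[G_i(\cdot,s)](t)+o(1),\qquad\operatorname{tr}_d(J_{ii}-J_{ji})=G_i+o(1). \tag{5.3}$$

### 5.3. Closing the equations

On $\mathcal G$, the equations of motion give
$$\begin{aligned}
\dot u_i&=-\frac1d\sum_jU'(h_{ij})(q_i-q_j),\\
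\partial_t^2\operatorname{tr}_dJ_{ii}&=-\frac1d\sum_j\Big[U''(h_{ij})\,r_{ij}\cdot(J_{ii}-J_{ji})r_{ij}+U'(h_{ij})\operatorname{tr}_d(J_{ii}-J_{ji})\Big]+O(d^{-1/2}),\\
\partial_t^2\frac{w_i^\perp(t)\cdot v_i^\perp(s)}d&=-\frac1d\sum_jU'(h_{ij}(t))\Big[r_{ij}\cdot v_i(s)+\frac{z_{ij}^\perp(t)\cdot v_i^\perp(s)}d\Big].
\end{aligned} \tag{5.4}$$
Let $X_{ij}$ be any of these summands, or $\chi(a_j)\Psi(h_{ij}(t))$. The law of $\bar h(r_{ij})$ gives
$$\frac1d\sum_j\mathbb E[1_{\mathcal G}X_{ij}]=\frac\varphi{N-1}\sum_{j\ne i}\int\Big(1+\frac{2h_0}d\Big)^{d/2-1}\mathbb E[1_{\mathcal G}X_{ij}\mid h_0]\,dh_0 . \tag{5.5}$$
The weight tends to $e^{h_0}$ and is at most $\max(e^{h_0},e^{h_0/2})$. We now justify passing to the limit in (5.5).

The events on which exactly one of $\omega,\omega^0$ is good have probability $O(e^{-cd})$. They are negligible even after multiplication by $N$ and a power of $d$.

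If both are good, their distance is at most $1$. Lemma 4.2 then gives $|X_{ij}|\le C(1+|\sigma\cdot v_i^0(s)|)$.

The two motions agree until the pair first touches. So $X_{ij}=0$ unless $h_0\le2\int_0^{\bar t}|\sigma\cdot\dot z^0_{ij}|$. By (1.8), this event has probability at most $C_\lambda e^{-\lambda h_0}$ for every $\lambda>0$.

These bounds give uniform integrability and domination in $h_0$. They also show that the $o(N)$ exceptional indices in (D) are negligible. We may therefore insert the limits of Section 5.2 into (5.5).

This proves the last assertion of the proposition. The first two lines of (5.4), with (5.2) and (5.3), give
$$\ddot Q_i=F_i+o(1),\qquad\mathcal L_iG_i(\cdot,s)=o(1).$$

For the third line, put $\Theta(t,s)=\int_0^t\Gamma_i(\alpha,s)\,d\alpha=\mathbb E[\eta_i(t)\xi_i(s)]$. By (5.1),
$$\partial_t^2\Theta(t,s)=-\Big\langle U'(h(t))\Big[\xi_i(s)-\int_0^s\dot G_i(s,\beta)U'(h(\beta))\,d\beta+\Theta(t,s)\Big]\Big\rangle_i+o(1).$$
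Gaussian integration by parts gives $\mathbb E[U'(h(t))\xi_i(s)]=\mathbb E[U''(h(t))\,h'[\Theta(\cdot,s)](t)]$. Hence, by (5.2),
$$\mathcal L_i\Theta(\cdot,s)(t)=\int_0^s\dot G_i(s,\beta)M_i(t,\beta)\,d\beta+o(1).$$
Since $\Theta(0,s)=0$, variation of constants yields
$$\Gamma_i(t,s)=\dot G_i(t,0)\,\Gamma_i(0,s)+\int_0^t\!\!\int_0^s\dot G_i(t,\alpha)M_i(\alpha,\beta)\dot G_i(s,\beta)\,d\beta\,d\alpha+o(1).$$
Taking $s=0$ and using symmetry gives $\Gamma_i(0,t)=\theta_i\dot G_i(t,0)+o(1)$. So $\mathbf S^d$ satisfies all three lines of (1.6) up to $o(1)$. This proves Proposition 5.1. ∎

## 6. Convergence for the random shift system

Fix $T<T_*$, and let
$$K\ge2+\sup_{a\in\mathcal A,\ t\le T}\big(|\dot Q_a(t)|^2+\Gamma_a(t,t)\big)^{1/2}.$$
Choose $\delta_d\to0$ so slowly that the empirical measure of $N$ independent labels is within $\delta_d$ of $f_0$, in the bounded Lipschitz metric, except with probability $e^{-d}$. This is possible by the bounded differences inequality. Call label sequences with this property *typical*.

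**Proposition 6.1.** *Uniformly over typical label sequences, (G1)–(G3) hold up to $T$ with probability at least $1-e^{-cd}$. The conclusions of Theorem 3.1 hold for each particle of the random shift system.*

*Proof.* Let $\mathbf S^*$ assign to $i$ the solution of (1.6) at the label $a_i$. The pair averages in Lemma 2.1 are continuous on a compact set of labels and times. So typicality gives $\|\mathbf S^*-\Phi_d\mathbf S^*\|_T\to0$.

Condition (4.5) holds for $\bar t=0$, by Lemma 4.1 and Gaussian tail bounds. Suppose it holds for some $\bar t\le T$. Proposition 5.1, (2.1) and Gronwall's lemma give $\|\mathbf S^d-\mathbf S^*\|_{\bar t}\to0$, together with convergence of $\dot Q_i$. By (SA), all speeds are at most $(K-1)\sqrt d$ up to $\bar t$, with probability at least $1-e^{-cd}$.

On the event of Lemma 4.1, accelerations are at most $A\sqrt d$ before $\tau$. Hence $\tau\ge\min(T,\bar t+1/(2A))$, and (4.5) holds at this later time, with a possibly smaller $c$. After finitely many steps we reach $T$.

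Parts (i) and (iii) now follow from (SA), Proposition 5.1 and Lemma 2.1.

For (ii), note that the law of the path $v_i^\perp$ and the event $\mathcal G_T$ are invariant under rotations of $\mathbb R^d$. A fixed number of coordinates therefore has the same law as the projection on an independent uniformly random orthonormal frame. Such a frame is asymptotically a family of independent Gaussian vectors divided by $\sqrt d$. So (i) identifies the finite-dimensional limits. Tightness holds because each coordinate of $\dot v_i^\perp$ has bounded second moment on $\mathcal G_T$. ∎

*Proof of Theorem 3.3.* Suppose $T_*<\infty$ and the speeds of the solution are bounded. Then $K$ and $\Lambda$ can be taken the same for all $T<T_*$. The bounds on good configurations give $\|\mathbf S^d\|_T\le C$, with $C$ independent of $T$. Typical labels are asymptotically dense in $\mathcal A$, so $\|\mathbf S\|_T\le C$. This contradicts Theorem 2.2.

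The random shift system conserves $\frac12\sum|v_i|^2+\sum_{i<j}U(h_{ij})$, whose expectation is at most $CNd$. If $U\ge0$, passing to the limit gives
$$\int\big(|\dot Q_a(t)|^2+\Gamma_a(t,t)\big)f_0(da)\le C\qquad\text{for all }t<T_* .$$
When $f_0$ has finite support, this bounds the speed of every label. ∎

## 7. Geometric estimates

From now on, the random shift system has independent labels with law $f_0$. Let $\mathcal G^*$ be the event that the labels are typical and (G1)–(G3) hold up to $T$. Then $\mathbb P(\mathcal G^*)\ge1-e^{-cd}$. All distances between positions in this section are transverse.

### 7.1. Neighbourhoods are trees

Put
$$K_1=\max_{\mathcal A}|q|+(K+AT)T,\qquad\ell=1+\frac{2K_1+1}{\sqrt d},\qquad p=\lceil d^{0.3}\rceil .$$
In either system, join $i$ and $j$ if $|r_{ij}|\le\ell$. In a motion with all $|w_i|\le K_1\sqrt d$, only joined particles can interact. Let $\mathcal N_k(i)$ be the subgraph induced by the vertices within graph distance $k$ of $i$. It is marked with the vectors $r$, the labels, and the Gaussians.

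Embed a marked tree in $\mathbb R^d$ by summing its edge vectors. Call it *proper* if it has at most $\exp(d^{0.85})$ vertices and, for any two distinct vertices,
$$0.999\le\frac{|y_k-y_l|^2}{\text{graph distance}(k,l)}\le1.001 .$$

**Lemma 7.1.** *The laws of $\mathcal N_{4p}(0)$ under $\mathbb P^0$ and of $\mathcal N_{4p}(1)$ in the random shift system are within $C\exp(-d^{0.8})$ in total variation. Each is a proper tree except with probability $C\exp(-d^{0.8})$.*

*Proof.* Let $\mathcal T$ be the Galton–Watson tree of depth $4p$ with Poisson offspring of mean $\mu=\rho|B_\ell|\le e^{C\sqrt d}$. Give it independent edge vectors uniform in $B_\ell$, and independent marks. Its expected size is at most $\exp(Cd^{0.8})$, so Markov's inequality controls the size.

An edge has $|r|^2\ge1-10^{-4}$ except with probability $e^{-cd}$. Given the lengths, the norm of a sum of $k$ edge vectors is an $\ell\sqrt k$-Lipschitz function of their directions, and its mean square is $\sum|r|^2$. By concentration on products of spheres [5], a given pair of vertices violates the distance condition with probability at most $Ce^{-cd}$, uniformly in $k\le8p$. A union bound shows that $\mathcal T$ is proper except with probability $\exp(-d^{0.8})$.

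A proper tree embeds in the torus, and its non-adjacent vertices are more than $\ell$ apart. The density with which the Poisson process produces a given proper tree with $n$ vertices is
$$\rho^{n-1}\exp\Big(-\rho\,\Big|\bigcup_kB(y_k,\ell)\Big|\Big), \tag{7.1}$$
where the union is over vertices of depth less than $4p$. The density for $\mathcal T$ is the same, with the sum of the volumes in place of the volume of the union, and so it is smaller. The total variation distance is thus at most the probability that $\mathcal T$ is not proper.

In the random shift system the graph is an Erdős–Rényi graph. Explore it breadth first, up to $n=\exp(d^{0.85})$ vertices. The Poisson approximation of the degrees, and the absence of extra edges, fail with probability at most $Cn^2\mu^2/N\le\exp(-d^{0.8})$. ∎

Call a particle $i$ of the gas *regular* if $\mathcal N_{4p}(i)$ is a proper tree that occurs as $\mathcal N_{4p}(1)$ for some configuration in $\mathcal G^*$. This condition defines an analytic set, so it is measurable. By Lemma 7.1, particle $0$ is regular except with $\mathbb P^0$-probability $C\exp(-d^{0.8})$.

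### 7.2. The reference motion

The *capped* equations are obtained from (4.1) by projecting each initial velocity onto the ball of radius $K\sqrt d$, and the total force on each particle onto the ball of radius $A\sqrt d$. Their solutions satisfy $|w_i|\le K_1\sqrt d$.

Let $\tilde w$ be the capped motion of the whole gas, with positions $\tilde x_i$ and transverse positions $\tilde y_i$. Let $\hat y_i(t)$ be the transverse position of $i$ under the capped motion of $\mathcal N_p(i)$ alone.

**Lemma 7.2.** *Let $i$ be regular, and let $w^*$ be the motion of any matching configuration in $\mathcal G^*$. On $[0,T]$:*

- *$|\tilde w_j-w_j^*|\le d^{-20}$ for all $j\in\mathcal N_{3p}(i)$;*
- *$|\hat y_i-\tilde y_i|\le d^{-10}$ and $|\dot{\tilde w}_i-\dot w_i^*|\le d^{-10}$;*
- *neither cap is active at particle $i$ in the motion $\tilde w$.*

*Proof.* Let $E_k(t)$ be the largest error $|\tilde w_j-w_j^*|$ at depth at most $k$, up to time $t$. Take $k<4p$. At a vertex of depth at most $k$, the capped force differs from the force in $w^*$ by at most $C\sqrt d\,E_{k+1}$.

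Indeed, if $E_{k+1}>1$, both forces are at most $A\sqrt d$. If $E_{k+1}\le1$, the gaps at this vertex differ by at most $5E_{k+1}$. Only pairs counted in (G2) can then act. The claim follows from (4.2), since the projection is $1$-Lipschitz and fixes the force in $w^*$.

Thus
$$E_k(t)\le C\sqrt d\int_0^t(t-s)E_{k+1}(s)\,ds,\qquad E_{4p}\le C\sqrt d .$$
After $p$ iterations, $E_{3p}(T)\le C\sqrt d\,(C\sqrt d)^p/(2p)!\le d^{-20}$, because $p^2\ge d^{0.6}$. The same argument, started at depth $p$, applies to $\hat y_i$.

The uncapped force on $i$ is now within $Cd^{-19}$ of the force in $w^*$, which is at most $(A-1)\sqrt d$. The remaining assertions follow. ∎

### 7.3. No ball is crowded

**Proposition 7.3.** *There is a set of* safe *particles, determined by the initial data, with the following properties.*

*(a) Safe particles are regular, and the expected number of unsafe particles is at most $C\rho L^d\exp(-d^{0.8})$.*

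*(b) For every $y\in\mathbb T_L^d$ and $t\le T$, at most $Cd^{1.1}$ safe particles have $|\tilde y_i(t)-y|\le1+2/d$.*

*Proof.* Choose a $\frac1d$-net of the torus with at most $L^d\exp(Cd\log d)$ points. Choose a grid of $C\sqrt d$ times such that capped particles move at most $1/d$ between grid times. Put $k=\lceil d^{1.1}\rceil$.

Call a net point $y$ *crowded* if, at some grid time, there are $k$ regular particles with $|\hat y_i-y|\le1+5/d$ whose mutual graph distances exceed $2p+1$. A particle is *safe* if it is regular and its initial position is more than $2$ away from every crowded point.

*Proof of (a).* Fix $y$ and a grid time. We bound the expected number of such ordered $k$-tuples by the Mecke formula.

The $k$ neighbourhoods of depth $p$ are disjoint, mutually non-adjacent trees, each with at most $\exp(d^{0.85})$ vertices. By the formula (7.1) for depth $p$, their joint density is at most the product of their separate densities times $e^{\rho V}$. Here $V$ is the sum of the overlap volumes of balls belonging to different trees.

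The centres of two such balls are more than $\ell$ apart, so their overlap is at most $(3/4)^{d/2}|B_\ell|$. Hence
$$\rho V\le k^2\exp(2d^{0.85})\,\mu\,(3/4)^{d/2}\le1 .$$
By translation invariance, the intensity of the points $\hat y_i$ is $\rho$. The expected number of ordered tuples is therefore at most $e\,(\rho|B_{1+5/d}|)^k\le e\,(Cd)^k$. Dividing by $k!$ and summing over grid times gives
$$\mathbb P(y\text{ is crowded})\le\exp(-d^{1.1}).$$

The number of particles within distance $2$ of $y$ has second moment at most $e^{Cd}$. By the Cauchy–Schwarz inequality, the expected number of particles within distance $2$ of a crowded point is at most $L^d\exp(-d^{1.1}/3)$. With Lemma 7.1, this proves (a).

*Proof of (b).* Let $\mathcal S$ be the set of particles counted in (b), and assume it is not empty. Their initial positions are within $1+o(1)$ of $y$, so the net point nearest to $y$ is not crowded. By Lemma 7.2, $\mathcal S$ does not contain $k$ particles at mutual graph distance greater than $2p+1$. It is therefore covered by fewer than $k$ trees $\mathcal N_{2p+1}(i)$ with $i\in\mathcal S$.

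In each tree, group the non-root members of $\mathcal S$ according to their parent. There are at most nine groups. Otherwise, choose one member from each of ten groups. Four of them have the same depth modulo $3$, and since their parents differ, their mutual graph distances are at least $3$. Their six squared distances then sum to at least $17.9$. But for four points within $1+o(1)$ of $y$, this sum is at most $16+o(1)$.

Call a group *heavy* if it has at least $100$ members. Write $100$ of their initial positions as $y_c+r_l$, where $c$ is the parent, and let $\bar r$ be the mean of the $r_l$. Properness gives $|r_l\cdot r_{l'}|\le0.002$ for $l\ne l'$, so $|\bar r|^2\le0.0121$. Averaging the inequalities $|y_c+r_l-y|^2\le1+o(1)$ gives
$$|y_c+\bar r-y|^2\le1+o(1)-0.999+|\bar r|^2\le0.0131+o(1).$$
Hence $|y_c-y|<\frac14$.

Two different parents of heavy groups would thus be joined by an edge of length less than $\frac12$, inside a proper tree. This is impossible. So all heavy groups, in all the trees, consist of neighbours of a single particle $c$. By Lemma 7.2 and (G3) at $c$, they have at most $d^{1.1}$ members in total. Therefore $|\mathcal S|\le d^{1.1}+901k$. ∎

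## 8. Convergence proof

We compare the true motion $w$ with $\tilde w$. Put $\varepsilon_i(t)=1$ for unsafe particles, and
$$\varepsilon_i(t)=\min\Big(1,\ \sup_{s\le t}|w_i(s)-\tilde w_i(s)|\Big)$$
for safe ones. Let $\mathcal E(t)=\sum_i\varepsilon_i(t)$. Write $y_j(t)=x_j^\perp(t)$, and let $\mathbf 1(y,y')$ be the indicator of $|y-y'|\le1+2/d$.

The pair force is bounded, has range $1$, and is $C$-Lipschitz in the variables $w$. Suppose $\varepsilon_i(t)<1$, and consider the force exerted by $j$ on $i$ in the two motions.

- If $\varepsilon_j(t)<1$, the difference is at most $C(\varepsilon_i+\varepsilon_j)\,\mathbf 1(\tilde y_i,\tilde y_j)$, and both particles are safe.
- If $\varepsilon_j(t)=1$, the difference is at most $C\varepsilon_j\big(\mathbf 1(\tilde y_i,y_j(t))+\mathbf 1(\tilde y_i,\tilde y_j)\big)$.

In the second case we know nothing about $y_j(t)$, but Proposition 7.3(b) holds for every centre. By Lemma 7.2, the caps are inactive at safe particles. Summing, we obtain
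$$\sum_{i:\ \varepsilon_i(t)<1}|\ddot w_i(t)-\ddot{\tilde w}_i(t)|\le Cd^{1.1}\,\mathcal E(t). \tag{8.1}$$
For each safe $i$, integrate twice up to the time when $\varepsilon_i$ reaches $1$. This gives
$$\mathcal E(t)\le\mathcal E(0)+Cd^{1.1}\int_0^t(t-s)\,\mathcal E(s)\,ds .$$
Hence $\mathcal E(T)\le\mathcal E(0)\exp(Cd^{0.55})$. Since $\mathcal E(0)$ is the number of unsafe particles, Proposition 7.3(a) yields
$$\frac{\mathbb E\,\mathcal E(T)}{\rho L^d}\le\exp\big(-\tfrac12d^{0.8}\big),\qquad\text{uniformly in }L\ge d. \tag{8.2}$$

By the Mecke formula, (8.1) and (8.2), the following holds with $\mathbb P^0$-probability tending to one. Particle $0$ is safe, and its true $w_0$ and $v_0$ stay within $d^{-10}$ of the reference ones on $[0,T]$.

Now fix $t\le T$. Consider the pairs $(i,j)$ with $\varepsilon_i(T)<1$ and $\varepsilon_j(T)>d^{-10}$ that are within interaction range at time $t$ in either motion. By Proposition 7.3(b), there are at most $Cd^{1.1}d^{10}\mathcal E(T)$ of them. So, with probability tending to one, particle $0$ has no such partner. The sum in Theorem 3.1(iii) then differs by $o(1)$ between the true and the reference motions.

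Finally, use Lemma 7.1 to couple the gas under $\mathbb P^0$ with the random shift system. With probability tending to one, the neighbourhoods of depth $4p$ coincide and are proper, and $\mathcal G^*$ occurs. By Lemma 7.2, the reference motions of particle $0$ and its neighbours then agree with those of the random shift system up to $d^{-10}$. Parts (i), (ii) and (iii) of Theorem 3.1 follow from Proposition 6.1. ∎
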